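\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newcommand{\Ff}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator*{\E}{\mathbb{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\title{Optimal Sumset Extraction by Low Degree Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sumset extractor is a Boolean function that is nearly balanced on $X+Y$ whenever $X$ and $Y$ are independent sources over $\Ff_2^n$ of min-entropy $k$. Alrabiah, Goodman, Mosheiff and Ribeiro showed that a random polynomial of degree $d$ is such an extractor, with constant error, for $k=O(dn^{1/\lfloor d/2\rfloor})$. For $d$ up to about $\log n$, no polynomial of degree $d$ can handle $k=o(dn^{1/(d-1)})$. They left open which exponent is correct, and whether the error can be made exponentially small.

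We show that $k=O(dn^{1/(d-1)})$ suffices for every $d\geq 4$, which closes the gap. For $d=3$, where the earlier bound is trivial, we show that a random polynomial is non-constant on all sumsets of min-entropy $O(n^{2/3})$. It is also an extractor with error $2^{-\Omega(n)}$ for every constant entropy rate, and with error $2^{-\Omega(\sqrt n)}$ for min-entropy $n^{1-\Om}$, where $\Om>0$ is an absolute constant.

The proofs resemble the erasure resilient low degree tester of Minzer and Zheng: they first commit to a subspace of intermediate dimension, and then use unstructured random points inside it. The low error result also needs an approximate duality theorem with a polynomial saving, which we prove.
\end{abstract}

\section{Introduction}

This paper studies how well polynomials of low degree extract randomness from the sum of two independent sources. A function $f:\Ff_2^n\to\Ff_2$ is a \emph{$(k,\eps)$-sumset extractor} if $f(X+Y)$ is within statistical distance $\eps$ of a uniform bit for all independent $X,Y$ of min-entropy at least $k$. It is a \emph{$k$-sumset disperser} if it is non-constant on $A+B$ whenever $|A|,|B|\geq 2^k$. The model was introduced by Chattopadhyay and Li~\cite{CL16}. It contains both affine sources and pairs of independent sources, and several other models reduce to it~\cite{CL22}.

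Low degree limits what can be achieved. Cohen and Tal~\cite{CT} proved that, for $d$ up to a small constant times $\log n$, every polynomial of degree $d$ is constant on an affine subspace of dimension $\Omega(dn^{1/(d-1)})$. An affine subspace is a sumset, so this is a lower bound on $k$ even for dispersers. They also showed that a random polynomial matches this bound on affine sources. For sumsets, Alrabiah, Goodman, Mosheiff and Ribeiro~\cite{AGMR} proved that a random polynomial works when $k=O(d(n/\eps^2)^{1/\lfloor d/2\rfloor})$. They left open the roughly quadratic gap between the two bounds, as well as the question of exponentially small error, even for small linear min-entropy.

The difficulty is that there are far more pairs $(A,B)$ than polynomials, so a direct union bound is useless. The solution in~\cite{AGMR} is to sample $s$ points of $A$ and $t$ points of $B$ in such a way that the values of $f$ on the $st$ sums are independent coin flips. Describing the sample takes $(s+t)n$ bits, so the union bound needs $s,t\geq n$. This calls for $n^2$ independent values. A subspace of dimension $k$ offers only about $k^d$ of them, and hence this argument cannot go below $k\approx n^{2/d}$.

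\paragraph{Our approach.}
Minzer and Zheng~\cite{MZ} test low degreeness against an online adversary by sampling in two stages. They fix a subspace, whose dimension is a parameter that can be tuned, and then query random points in it. No pattern is imposed on these points, since a count of monomials shows that they support a parity check. Our sampling from a source has two similar stages, but we stay on the other side of the count, where the points support no parity check. The benefit is that after paying $nD$ bits for a subspace of dimension $D$, each point in it costs only $D$ bits. We read the dimension $D$ off the source. It turns out that a source which forces $D$ to be large also supplies enough independent values to pay for it.

\subsection{Our Results}

A \emph{random polynomial of degree $d$} is a uniformly random multilinear polynomial of degree at most $d$ in $n$ variables over $\Ff_2$. We treat degree at least four and degree three separately.

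\begin{theorem}[Degree at Least Four]\label{th:main}
There is an absolute constant $C$ such that the following holds for all $d\geq4$ and $0<\eps<1$. If $k$ is an integer with
\[
k\;\geq\; Cd\left((n/\eps^4)^{1/(d-1)}+\eps^{-4/(\lfloor d/2\rfloor-1)}\right),
\]
then a random polynomial of degree $d$ is a $(k,\eps)$-sumset extractor with probability at least $1-2^{-n}$.
\end{theorem}

For constant $\eps$, and more generally for $\eps\geq2^{-d}$, the requirement is $k=O(dn^{1/(d-1)})$. This matches the lower bound of~\cite{CT} up to an absolute constant. For example, the threshold for degree $4$ is $\Theta(n^{1/3})$ and for degree $5$ it is $\Theta(n^{1/4})$. The previous upper bound was $O(\sqrt n)$ in both cases.

\begin{theorem}[Cubic Case]\label{th:cubic}
With probability at least $1-2^{-n}$, a random polynomial of degree $3$ is a $40n^{2/3}$-sumset disperser.
\end{theorem}

For cubics we can also make the error exponentially small.

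\begin{theorem}[Low Error]\label{th:low}
There is an absolute constant $C$ such that, with probability at least $1-2^{-n}$, a random polynomial of degree $3$ is a $(k,2^{-n(k/Cn)^C})$-sumset extractor for every integer $k\leq n$. In particular:
\begin{itemize}
\item \textbf{Linear entropy:} for constant $\delta>0$ and $k\geq\delta n$, the error is $2^{-\Omega(n)}$.
\item \textbf{Polynomial entropy:} for $k\geq n^{1-1/(2C)}$, the error is $2^{-\Omega(\sqrt n)}$.
\end{itemize}
\end{theorem}

Degree three is the least possible here, since a quadratic is constant on an affine subspace of dimension about $n/2$. Theorem~\ref{th:low} follows from Theorem~\ref{th:cubic} and the next result.

\begin{theorem}[Approximate Duality]\label{th:duality}
There are absolute constants $c>0$ and $C$ such that the following holds for all $r,\ell\geq1$. Let $M:A\times B\to\Ff_2$ be a matrix of rank at most $r$ over $\Ff_2$ with $|\E_{a,b}(-1)^{M(a,b)}|\geq2^{-\ell}$. Then $M$ is constant on a rectangle $A'\times B'$ with
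\[
|A'||B'|\geq 2^{-Cr^{1-c}\ell^{c}}|A||B|.
\]
\end{theorem}

\subsection{Proof Overview}

Think of $d$ and $\eps$ as constants. Suppose first that $A$ lies in a subspace of dimension $D$, while $B$ is not concentrated in any subspace of dimension $O(D)$. We sample about $k^{d-1}$ points of $A$, and a large constant times $D$ linearly independent points of $B$. The sums give $\Theta(k^{d-1}D)$ coin flips. This pays for the points of $A$, which cost $D$ bits each. It also pays the $O(nD)$ bits for everything else, as soon as $k^{d-1}\gg n$.

The other extreme is that both sets lie in subspaces of dimension $O(D)$, and no large part of either lies in a subspace of dimension $D$. Now we can sample about $k^iD$ points of $A$ and $k^jD$ points of $B$, where $i+j=d-2$. Since $D\gtrsim k$, the $k^{d-2}D^2$ coin flips pay for the subspaces. They pay for the points provided that $i,j\geq1$, which is where we use $d\geq4$. A greedy procedure cuts almost all of an arbitrary rectangle $A\times B$ into rectangles of these two kinds.

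For cubics we use only the first kind of sample. The coin flips then cancel the cost of the points exactly, and the gain comes from the fact that a large set contains many samples. To reduce the error we use that the matrix $f(a+b)$ of a cubic has rank $O(n)$. We prove Theorem~\ref{th:duality} by repeatedly passing to a large submatrix whose rank is smaller by a constant factor.

\subsection{Related Work}

The closest work is~\cite{AGMR}. We take from it the plan of bounding the bias on a small random sample with independent values, and the use of a linear hash function to place the sample on vectors of low Hamming weight. The underlying rank estimates go back to Keevash and Sudakov~\cite{KS} and Ben-Eliezer, Hod and Lovett~\cite{BHL}; see also~\cite{GGHNY}. Our additions are the intermediate subspace, the linearly independent points inside each fiber of the hash function, and the decomposition by dimension. When $\eps$ is a large enough negative power of $n$, the bound of~\cite{AGMR} can be better than Theorem~\ref{th:main}.

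Two-stage sampling also appears in~\cite{MZ}, and was developed further for testing by Kelman, Meir and Zheng~\cite{KMZ}. With no restriction on the degree, logarithmic min-entropy and constant error are achieved by a random function~\cite{Mra}, and explicitly by Li~\cite{Li}. Our extractors are not explicit, although for constant $d$ they can be sampled and evaluated in polynomial time.

Approximate duality, and its use for turning dispersers of low rank into extractors of low error, are due to Ben-Sasson and Ron-Zewi~\cite{BZ}. Assuming the polynomial Freiman--Ruzsa conjecture, now a theorem~\cite{GGMT}, they obtained density $2^{-\delta r}$ for each constant $\delta>0$. Ben-Sasson, Lovett and Ron-Zewi~\cite{BLZ} obtained density $2^{-O(r/\log r)}$ for $\ell\leq\sqrt r$. To our knowledge no polynomial saving was known before Theorem~\ref{th:duality}. In~\cite{AGMR}, approximate duality is used to get low error \emph{two-source} extractors of degree $4$ for linear min-entropy. In our proof, the passage to sums of many copies follows Bourgain~\cite{Bou}. The idea of applying a Freiman--Ruzsa theorem in successive quotients appears in work of Green, Manners and Tao~\cite{GMT}.

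\section{Preliminaries}

\subsection{Notations}

Subspaces are linear, and $\dim X$ is the dimension of the linear span of a set $X$. Logarithms are in base $2$. For $f:\Ff_2^n\to\Ff_2$ and $A,B\subseteq\Ff_2^n$, put
\[
\Delta(A,B)=\Big|\sum_{a\in A,\,b\in B}(-1)^{f(a+b)}\Big|,\qquad \bias(A,B)=\frac{\Delta(A,B)}{|A||B|}.
\]
For integer $k$, a source of min-entropy $k$ is a convex combination of uniform distributions on sets of size $2^k$. Hence $f$ is a $(k,\eps)$-sumset extractor if $\bias(A,B)\leq2\eps$ whenever $|A|=|B|=2^k$.

\begin{definition}
A set $X\subseteq\Ff_2^n$ is $(D,T)$-evasive if every subspace of dimension at most $D$ contains fewer than $T$ points of $X$.
\end{definition}

\subsection{Hashing and Independent Grids}

We need a hash function that splits two given sets evenly.

\begin{lemma}\label{lm:hash}
Let $A,B\subseteq\Ff_2^n$ have size at least $2^{5m}$, and let $\eta^22^m\geq4$. There is a linear map $\pi:\Ff_2^n\to\Ff_2^{2m}$ such that
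\[
\big||X\cap\pi^{-1}(w)|-2^{-2m}|X|\big|\leq\eta\,2^{-2m}|X|\qquad\text{for all } w\in\Ff_2^{2m}\text{ and }X\in\{A,B\}.
\]
\end{lemma}
\begin{proof}
A random affine map has pairwise independent values. So the number of points of $X$ sent to $w$ has mean $2^{-2m}|X|\geq2^{3m}$, and its variance is at most its mean. By Chebyshev's inequality and a union bound, the requirement fails with probability at most $2\cdot2^{2m}/(\eta^22^{3m})\leq1/2$. Dropping the constant term of the map only relabels the fibers.
\end{proof}

An $s\times t$ \emph{grid} is a list of rows $a_1,\dots,a_s\in\Ff_2^n$ and columns $b_1,\dots,b_t\in\Ff_2^n$. Its \emph{entries} are the $st$ sums of a row and a column. The grid is \emph{independent} (for degree $d$) if, for each entry, some polynomial of degree at most $d$ is $1$ on this entry and $0$ on the other $st-1$. In that case the values of a random polynomial of degree $d$ on the entries are independent uniform bits.

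Let $\mathcal S_i$ be the set of vectors of Hamming weight exactly $i$ in $\Ff_2^m$.

\begin{definition}
Let $\pi:\Ff_2^n\to\Ff_2^{2m}$ be linear and let $y,z\in\Ff_2^{2m}$. A grid has shape $(i,j,\alpha,\beta)$ with respect to $\pi,y,z$ if it consists of $\alpha$ rows in $\pi^{-1}(y+(u,0))$ for each $u\in\mathcal S_i$, and $\beta$ columns in $\pi^{-1}(z+(0,v))$ for each $v\in\mathcal S_j$. The rows of $u$ and the columns of $v$ form the cell $(u,v)$.
\end{definition}

Such a grid has $s=\alpha\binom mi$ and $t=\beta\binom mj$.

\begin{lemma}\label{lm:indep}
A grid of shape $(i,j,\alpha,\beta)$ is independent for degree $d$ in each of the following cases.
\begin{enumerate}
\item $(i,j,\alpha)=(d-1,0,1)$, and the columns are linearly independent.
\item $i+j=d-2$, and in every cell the $\alpha+\beta$ rows and columns are linearly independent.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a row $a$ and a column $b$ in the cell $(u,v)$. Let $P(x)$ be the product of the coordinates of $\pi(x)+y+z$ that lie in the support of $(u,v)$. It has degree at most $i+j$. On an entry of the cell $(u',v')$ we have $\pi(x)+y+z=(u',v')$, a vector of the same weight as $(u,v)$. So $P$ is $1$ on the entries of the cell $(u,v)$ and $0$ on all other entries.

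In the first case, let $\lambda$ be a linear form that is $1$ on $b$ and $0$ on the other columns, and take $P(x)\lambda(x+a)$. In the second case, let $\lambda$ be a linear form that is $1$ on $a$ and $0$ on the other $\alpha+\beta-1$ vectors of the cell. Define $\lambda'$ in the same way for $b$, and take $P\lambda\lambda'$.
\end{proof}

\subsection{Facts from Additive Combinatorics}

This subsection is used only in Section~\ref{sec:low}. For a distribution $\mu$ on a finite vector space over $\Ff_2$, let $\|\mu\|_2^2=\sum_x\mu(x)^2$, and let $H(\mu)=-\log\|\mu\|_2^2$ be its collision entropy. We write $\mu^{*t}$ for the distribution of the sum of $t$ independent samples, and $\mu/W$ for the image of $\mu$ modulo a subspace $W$. The quantity $H(\mu^{*t})$ is non-decreasing in $t$, and $(\mu/W)^{*t}=\mu^{*t}/W$. The largest point mass $p$ of $\mu$ satisfies $p^2\leq2^{-H(\mu)}\leq p$.

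\begin{theorem}[Weighted Balog--Szemer\'edi--Gowers Lemma~\cite{BG,Tao}]\label{th:bsg}
If $K\geq2$ and $\|\nu*\nu\|_2\geq\|\nu\|_2/K$, then there is a set $S$ with $|S+S|\leq K^{O(1)}|S|$, $|S|\leq K^{O(1)}\|\nu\|_2^{-2}$ and $\nu(S)\geq K^{-O(1)}$. The implied constants are absolute.
\end{theorem}

\begin{theorem}[Polynomial Freiman--Ruzsa Theorem~\cite{GGMT}]\label{th:pfr}
A nonempty set $S\subseteq\Ff_2^r$ with $|S+S|\leq K|S|$ is covered by at most $2K^{12}$ cosets of a subspace of size at most $|S|$.
\end{theorem}

Applying the second theorem to the set given by the first, and keeping the heaviest coset, gives the following.

\begin{lemma}\label{lm:flat}
There is an absolute integer $C_0\geq1$ such that if $\kappa\geq1$ and $H(\nu*\nu)\leq H(\nu)+2\kappa$, then some subspace $W$ satisfies $\dim W\leq H(\nu)+C_0\kappa$ and $H(\nu/W)\leq2C_0\kappa$.
\end{lemma}

\section{Degree at Least Four: Proof of Theorem~\ref{th:main}}

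Throughout this section fix
\[
\eta=\eps/4,\qquad\Lambda=\lceil4/\eta^2\rceil,\qquad\rho=4\Lambda,\qquad i=\lceil d/2\rceil-1,\qquad j=\lfloor d/2\rfloor-1 .
\]
Thus $i\geq j\geq1$ and $i+j=d-2$. Let $m=\lceil d(64\Lambda^2n)^{1/(d-1)}+d(64\Lambda^2)^{1/j}\rceil$. Since $\binom me\geq(m/d)^e$ for $e\leq d$, we have
\begin{equation}\label{eq:m}
\binom m{d-1}\geq64\Lambda^2n,\qquad\binom mi\geq64\Lambda^2,\qquad\binom mj\geq64\Lambda^2 .
\end{equation}
The first inequality gives $2^m\geq1024n/\eta^4$. In particular $2n/\eta\leq2^m$, and Lemma~\ref{lm:hash} applies with this $\eta$. If the constant in Theorem~\ref{th:main} is large enough then $k\geq19m$. We may assume that $k\leq n$, as there are no sources otherwise. We use three thresholds for the size of a set:
\[
K_1=2^{5m},\qquad K_2=2^{12m},\qquad K_3=2^{18m}.
\]

\subsection{A Union Bound over Cheap Grids}

We first isolate the only property of a random polynomial that we need.

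\begin{definition}
An $s\times t$ grid is cheap if there are integers $D_1,D_2\geq1$ such that the rows span dimension at most $D_1$, the columns span dimension at most $D_2$, and
\[
st\geq\Lambda\big(D_1(n+s)+D_2(n+t)\big).
\]
\end{definition}

\begin{lemma}\label{lm:union}
With probability at least $1-2^{-n}$ over a random polynomial $f$ of degree $d$, the average of $(-1)^f$ over the entries of every cheap independent grid is at most $\eta$ in absolute value.
\end{lemma}
\begin{proof}
Fix $s,t,D_1,D_2$ and put $w=D_1(n+s)+D_2(n+t)$, so that $st\geq\Lambda w$. The rows are determined by $D_1$ spanning vectors and $D_1$ coefficients for each row, and similarly for the columns. So there are at most $2^w$ grids with these parameters. By Hoeffding's inequality, an independent one violates the conclusion with probability at most $2e^{-\eta^2st/2}\leq2\cdot2^{-2w}$. The total failure probability is at most
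\[
2\Big(\sum_{D,s\geq1}2^{-D(n+s)}\Big)^2\leq8\cdot2^{-2n}\leq2^{-n}.\qedhere
\]
\end{proof}

For the rest of the section, $f$ is a fixed polynomial that satisfies the conclusion of Lemma~\ref{lm:union}.

\subsection{Sampling a Grid from a Sumset}

We bound the bias on a rectangle by sampling a grid from it as in Algorithm~\ref{alg:sample}.

\begin{algorithm}[!ht]
\caption{Sampling a grid from sets $A,B$ of size at least $K_1$}
\label{alg:sample}
\begin{algorithmic}[1]
\Procedure{RandomGrid}{$A,B,i',j',\alpha,\beta$}
\State Fix a map $\pi$ as in Lemma~\ref{lm:hash}.
\State Choose $y,z\in\Ff_2^{2m}$ uniformly and independently.
\State For each $u\in\mathcal S_{i'}$, draw $\alpha$ independent uniform rows from $A\cap\pi^{-1}(y+(u,0))$.
\State For each $v\in\mathcal S_{j'}$, draw $\beta$ independent uniform columns from $B\cap\pi^{-1}(z+(0,v))$.
\State \Return the grid, which has shape $(i',j',\alpha,\beta)$.
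\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lm:sample}
If Algorithm~\ref{alg:sample} returns a cheap independent grid with probability at least $1-\eta$, then $\bias(A,B)\leq4\eta$.
\end{lemma}
\begin{proof}
Each row is a uniform point of $A$ in a uniformly random fiber of $\pi$. By Lemma~\ref{lm:hash}, its distribution is within statistical distance $\eta/2$ of uniform on $A$. The same holds for each column and $B$, and the rows are independent of the columns. So the expected average of $(-1)^f$ over the grid is within $2\eta$ of $\E_{a\in A,b\in B}(-1)^{f(a+b)}$. By the choice of $f$, this expected average is at most $\eta+\eta$ in absolute value.
\end{proof}

Evasiveness makes the sampled points linearly independent. Suppose that $X\in\{A,B\}$ is $(D,T)$-evasive and $|X|\geq2^{6m}T$. Then $D<n$, and each fiber of $\pi$ contains at least $2^{4m-1}T$ points of $X$. Therefore a uniform point $x$ of $X$ in any given fiber satisfies
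\begin{equation}\label{eq:avoid}
\Pr[x\in W]\leq2^{1-4m}\qquad\text{for every subspace $W$ of dimension at most $D$.}
\end{equation}

We now handle the two kinds of rectangles from the overview.

\begin{lemma}[Unbalanced Rectangles]\label{lm:unbalanced}
Let $E$ be an integer. Suppose that $|A|\geq K_1$ and $\dim A\leq E$, and that $B$ is $(\rho E,K_2)$-evasive with $|B|\geq K_3$. Then $\bias(A,B)\leq4\eta$.
\end{lemma}
\begin{proof}
Sample a grid of shape $(d-1,0,1,\rho E)$, so that $s=\binom m{d-1}$ and $t=\rho E<n$. Expose the columns one at a time. By~\eqref{eq:avoid}, they are linearly dependent with probability at most $n2^{1-4m}\leq\eta$. Otherwise the grid is independent by Lemma~\ref{lm:indep}.

The grid is always cheap, with $D_1=E$ and $D_2=t$. Indeed $s\geq4\Lambda n$ by~\eqref{eq:m}, so
\[
\Lambda E(n+s)\leq2\Lambda Es=st/2\qquad\text{and}\qquad\Lambda t(n+t)\leq2\Lambda nt\leq st/2 .
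\]
Now apply Lemma~\ref{lm:sample}.
\end{proof}

\begin{lemma}[Balanced Rectangles]\label{lm:balanced}
Let $\alpha,\beta\geq m$ be integers and let $|A|,|B|\geq2^{6m}K_1$. Suppose that
\begin{itemize}
\item $A$ is $(2\alpha,K_1)$-evasive and $\dim A\leq4\rho\beta$,
\item $B$ is $(2\beta,K_1)$-evasive and $\dim B\leq4\rho\alpha$.
\end{itemize}
Then $\bias(A,B)\leq4\eta$.
\end{lemma}
\begin{proof}
By symmetry assume $\alpha\leq\beta$, so that $\alpha+\beta\leq2\beta<n$. Sample a grid of shape $(i,j,\alpha,\beta)$. In a fixed cell, expose the rows and then the columns. Each row is preceded by fewer than $2\alpha$ vectors, and each column by fewer than $2\beta$. By~\eqref{eq:avoid}, the vectors of the cell are linearly dependent with probability at most $n2^{1-4m}$. There are at most $2^{2m}$ cells, so by Lemma~\ref{lm:indep} the grid is independent with probability at least $1-2n2^{-2m}\geq1-\eta$.

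To see that the grid is cheap, take $D_1=4\rho\beta$ and $D_2=4\rho\alpha$. Recall that $s=\alpha\binom mi$ and $t=\beta\binom mj$, and note that $m\binom mi\binom mj\geq\binom m{d-1}$. By~\eqref{eq:m},
\[
\frac{D_1s}{st}=\frac{16\Lambda}{\binom mj}\leq\frac1{4\Lambda}\qquad\text{and}\qquad\frac{D_1n}{st}=\frac{16\Lambda n}{\alpha\binom mi\binom mj}\leq\frac{16\Lambda n}{\binom m{d-1}}\leq\frac1{4\Lambda}.
\]
The same bounds hold for $D_2t$ and $D_2n$. Adding the four terms shows that the grid is cheap, and Lemma~\ref{lm:sample} applies.
\end{proof}

\subsection{Decomposing Arbitrary Sources}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $|A|=|B|=2^k$. Partition $A$ into \emph{blocks} of size $K_2$ by repeatedly removing a subset of size $K_2$ whose span has the least possible dimension. Let $A_D$ be the union of the blocks of dimension exactly $D$. All of $A_D$ was still present when the first of these blocks was chosen, so $A_D$ is $(D-1,K_2)$-evasive. Define $B_D$ in the same way.

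Fix $D_1,D_2\in\{1,\dots,n\}$ and write $A'=A_{D_1}$ and $B'=B_{D_2}$. We claim that
\begin{equation}\label{eq:level}
\Delta(A',B')\leq6\eta|A'||B'|+K_3(|A'|+|B'|).
\end{equation}
Put $E_1=\lfloor(D_2-1)/\rho\rfloor$ and $E_2=\lfloor(D_1-1)/\rho\rfloor$. From each block of $A'$, remove subsets of size $K_1$ and dimension at most $E_1$ for as long as possible. Call the removed subsets \emph{thin}, and call the rest of the block its \emph{core}. Each core is $(E_1,K_1)$-evasive and has dimension at most $D_1$. Let $A^{\rm thin}$ and $A^{\rm core}$ be the unions of the thin sets and of the cores. Do the same in $B'$, with $E_2$ in place of $E_1$. This splits $A'\times B'$ into three parts.

\begin{itemize}
\item \emph{The part $A^{\rm thin}\times B'$.} The set $B'$ is $(\rho E_1,K_2)$-evasive, as $\rho E_1\leq D_2-1$. If $|B'|\geq K_3$, then Lemma~\ref{lm:unbalanced} applies to each thin set together with $B'$. Otherwise this part has at most $K_3|A'|$ pairs.

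\item \emph{The part $A^{\rm core}\times B^{\rm thin}$.} The set $A^{\rm core}\subseteq A'$ is $(\rho E_2,K_2)$-evasive. If $|A^{\rm core}|\geq K_3$, then Lemma~\ref{lm:unbalanced}, with the two sides exchanged, applies to $A^{\rm core}$ together with each thin set. Otherwise this part has at most $K_3|B'|$ pairs.

\item \emph{The part $A^{\rm core}\times B^{\rm core}$.} Cores of size less than $\eta K_2$ cover at most an $\eta$ fraction of $A'$ and of $B'$, so they account for at most $2\eta|A'||B'|$ pairs. The other cores have size at least $\eta K_2\geq2^{6m}K_1$. Put $\alpha=\max(m,\lfloor E_1/2\rfloor)$ and $\beta=\max(m,\lfloor E_2/2\rfloor)$. A core of $A'$ is $(2\alpha,K_1)$-evasive, because either $2\alpha\leq E_1$ or $2^{2\alpha}=2^{2m}<K_1$. Its dimension is at most $D_1\leq\rho(E_2+1)\leq4\rho\beta$. The symmetric statements hold for the cores of $B'$. So Lemma~\ref{lm:balanced} applies to every remaining pair of cores.
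\end{itemize}

The rectangles to which we applied a lemma are disjoint and have bias at most $4\eta$. Bounding the contribution of every other pair by $1$ gives~\eqref{eq:level}. Summing over $D_1$ and $D_2$,
\[
\bias(A,B)\leq6\eta+2nK_32^{-k}\leq6\eta+2n2^{-m}\leq7\eta\leq2\eps.\qedhere
\]
\end{proof}

\section{The Cubic Case: Proof of Theorem~\ref{th:cubic}}

For $d=3$ the proof of Lemma~\ref{lm:balanced} breaks down, as one of $i,j$ is zero. We use unbalanced grids instead, with exactly as many columns as the dimension of the subspace that contains the rows. Put $m=\lceil4n^{2/3}\rceil$ and $s=\binom m2$. Then $m\geq4$, $ms\geq m^3/4\geq16n^2$ and $8m\leq40n^{2/3}$. We may assume $8m\leq n$, since otherwise the theorem is vacuous.

\begin{definition}
A frame consists of a subspace $U\subseteq\Ff_2^n$ of some dimension $D\geq1$, a linear map $\pi:\Ff_2^n\to\Ff_2^{2m}$, linearly independent vectors $b_1,\dots,b_D\in\ker\pi$, and a bit $\gamma$. A solution of the frame is a tuple $(a_u)_{u\in\mathcal S_2}$ of points of $U$ such that $\pi(a_u)=(u,0)$ and $f(a_u+b_p)=\gamma$ for all $u\in\mathcal S_2$ and $p\leq D$.
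\end{definition}

\begin{lemma}\label{lm:frames}
With probability at least $1-2^{-n}$ over a random polynomial $f$ of degree $3$, every frame has fewer than $2^{ms}$ solutions.
\end{lemma}
\begin{proof}
Fix a frame. There are at most $2^{Ds}$ tuples in $U$ with $\pi(a_u)=(u,0)$. Together with $b_1,\dots,b_D$, each of them forms a grid of shape $(2,0,1,D)$, which is independent by Lemma~\ref{lm:indep}. So each tuple is a solution with probability $2^{-Ds}$, and the expected number of solutions is at most $1$. By Markov's inequality, there are at least $2^{ms}$ solutions with probability at most $2^{-ms}\leq2^{-16n^2}$. For each $D$ there are at most $2^{n^2}$ choices for each of $U$, $\pi$ and $(b_1,\dots,b_D)$. A union bound over the at most $2n2^{3n^2}$ frames finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cubic}]
Suppose that $f$ equals a constant $\gamma$ on $A+B$, where $|A|,|B|\geq2^{8m}$. We exhibit a frame with at least $2^{ms}$ solutions.

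Among all sets of size $2^{5m}$ that are contained in $A$ or contained in $B$, let $S$ have the least dimension $D$. By symmetry assume $S\subseteq A$, and let $U$ be its span. Apply Lemma~\ref{lm:hash} to $S$ and $B$ with $\eta=1/2$ to get $\pi$. The set $B\cap\ker\pi$ has at least $2^{6m-1}\geq2^{5m}$ points. By the minimality of $D$, it contains linearly independent vectors $b_1,\dots,b_D$. This defines a frame.

Every choice of points $a_u\in S\cap\pi^{-1}((u,0))$ is a solution of this frame. Each of these $s$ sets has at least $2^{3m-1}\geq2^m$ points, so there are at least $2^{ms}$ solutions. By Lemma~\ref{lm:frames}, this happens with probability at most $2^{-n}$.
\end{proof}

\section{Low Error Extractors}\label{sec:low}

In this section we prove Theorem~\ref{th:duality} and deduce Theorem~\ref{th:low}. Let $C_0$ be the constant of Lemma~\ref{lm:flat}, and fix
\[
J=100C_0,\qquad c=\frac1{2J},\qquad C_1=10(5+2J).
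\]

\subsection{Distributions Whose Sums Grow Slowly}

Suppose that a long sum of samples from $\mu$ has entropy $h$. The next lemma finds a subspace, of dimension not much larger than $h$, modulo which a single sample has entropy much smaller than $h$.

\begin{lemma}\label{lm:quotient}
Let $g\geq0$ be an integer and let $t=2^{Jg}$. If $H(\mu^{*t})\leq h$, then there is a subspace $W$ with
\[
\dim W\leq1.2h\qquad\text{and}\qquad H(\mu/W)\leq2^{-g}h+2J .
\]
\end{lemma}
\begin{proof}
We use induction on $g$. If $g=0$ or $h\leq2J$, take $W=\{0\}$. Otherwise put $t'=2^{J(g-1)}$. We get from $\mu^{*t'}$ to $\mu^{*t}$ by $J$ doublings, during which the entropy stays in $[0,h]$. So some $\nu=\mu^{*t''}$ with $t'\leq t''<t$ has $H(\nu*\nu)\leq H(\nu)+h/J$.

Lemma~\ref{lm:flat}, with $\kappa=h/(2J)\geq1$, gives a subspace $W_1$ with $\dim W_1\leq1.005h$ and $H(\nu/W_1)\leq h/100$. Hence $H((\mu/W_1)^{*t'})\leq h/100$. Apply the induction hypothesis to $\mu/W_1$ in the quotient space. It gives $W\supseteq W_1$ with $\dim W\leq1.005h+0.012h$ and $H(\mu/W)\leq2^{-(g-1)}h/100+2J$.
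\end{proof}

\subsection{Approximate Duality}

\begin{proof}[Proof of Theorem~\ref{th:duality}]
Write $\Phi=r^{1-c}\ell^c$. We show by induction on $\lceil r\rceil$ that $M$ is constant on a rectangle of density at least $2^{-C_1\Phi}$.

Suppose first that $r\leq30\cdot4^J\ell$. The matrix has at most $2^r$ distinct rows. The copies of the most common row, together with at least half of the columns, form a constant rectangle of density at least $2^{-r-1}$. This is enough, since $r+1\leq2(r/\ell)^c\Phi\leq8\Phi$. From now on assume $r>30\cdot4^J\ell$. In particular $1\leq\ell\leq\Phi$.

\paragraph{Making every row and column biased.}
Choose $\sigma\in\{1,-1\}$ so that the entries of $\sigma(-1)^M$ sum to at least $2^{-\ell}|A||B|$. For as long as possible, delete a row whose current sum is less than $2^{-\ell-2}|B|$, or a column whose current sum is less than $2^{-\ell-2}|A|$. The total sum drops by at most $2^{-\ell-1}|A||B|$. So the remaining rectangle $A_1\times B_1$ has density at least $2^{-\ell-1}$. Within it, each row and each column has average at least $2^{-\ell-2}$.

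\paragraph{Finding a subspace.}
Write $M(a,b)=\langle\phi(a),\psi(b)\rangle$ with $\phi(a),\psi(b)\in\Ff_2^{\lfloor r\rfloor}$. Let $\mu$ and $\nu$ be the distributions of $\phi(a)$ and $\psi(b)$ for uniform $a\in A_1$ and $b\in B_1$. For distributions $\mu',\nu'$ put $\Gamma(\mu',\nu')=\E_{x\sim\mu',y\sim\nu'}(-1)^{\langle x,y\rangle}$. For even $t$, Jensen's inequality gives
\[
\Gamma(\mu',\nu')^t\leq\E_{y\sim\nu'}\Big(\E_{x\sim\mu'}(-1)^{\langle x,y\rangle}\Big)^t=\Gamma(\mu'^{*t},\nu').
\]
We apply this once on each side, and then use Cauchy--Schwarz and Parseval's identity:
\[
2^{-(\ell+2)t^2}\leq\Gamma(\mu,\nu)^{t^2}\leq\Gamma(\mu^{*t},\nu^{*t})\leq2^{r/2}\|\mu^{*t}\|_2\|\nu^{*t}\|_2 .
\]
Thus $H(\mu^{*t})+H(\nu^{*t})\leq r+6\ell t^2$.

Take $t=2^{Jg}$, where $g$ is the largest integer with $30\ell t^2\leq r$. Then $g\geq1$, and maximality gives $2^{-g}\leq2(30\ell/r)^c\leq4(\ell/r)^c$. The two entropies sum to at most $1.2r$, so by symmetry we may assume $H(\mu^{*t})\leq0.6r$. By Lemma~\ref{lm:quotient} there is a subspace $W$ with
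\[
\dim W\leq0.72r\qquad\text{and}\qquad H(\mu/W)\leq2.4\Phi+2J .
\]

\paragraph{Reducing the rank.}
Let $A_2$ be the set of $a\in A_1$ for which $\phi(a)$ lies in the heaviest coset of $W$. Then $|A_2|\geq2^{-2.4\Phi-2J}|A_1|$. On $A_2\times B_1$, the matrix $M$ has rank at most $0.72r+1\leq0.8r$. The average of $\sigma(-1)^M$ there is at least $2^{-\ell-2}$, because this holds in every row. Apply the induction hypothesis with parameters $0.8r$ and $\ell+2\leq3\ell$. It gives a constant rectangle whose density in $A\times B$ is at least $2^{-w}$, where
\[
w=(\ell+1)+(2.4\Phi+2J)+C_1(0.8r)^{1-c}(3\ell)^c\leq(5+2J)\Phi+0.9C_1\Phi=C_1\Phi .
\]
Here we used that $0.8^{1-c}3^c\leq0.9$ for $c\leq1/20$.
\end{proof}

\subsection{From Dispersers to Extractors}

\begin{lemma}\label{lm:rank}
If $f:\Ff_2^n\to\Ff_2$ has degree at most $3$, then the matrix $(f(a+b))_{a,b}$ has rank at most $2n+2$ over $\Ff_2$.
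\end{lemma}
\begin{proof}
The polynomial $f(a+b)+f(a)+f(b)+f(0)$ has degree at most $3$, and it vanishes when $a=0$ or $b=0$. So each of its monomials contains exactly one variable of $a$ or exactly one variable of $b$. It can therefore be written as $\sum_pa_pQ_p(b)+\sum_pb_pQ'_p(a)$, which has rank at most $2n$. The terms $f(a)$ and $f(b)+f(0)$ add at most $2$ to the rank.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:low}]
Take $C=8C_1$, so that $C\geq\max(80,1/c)$. Let $f$ be a cubic that satisfies the conclusion of Theorem~\ref{th:cubic}. Fix $k\leq n$ and put $\ell=n(k/Cn)^C$. If $\ell<1$ there is nothing to prove, as the error of a one-bit output is at most $1/2$. If $\ell\geq1$, then $k\geq Cn^{1-1/C}\geq80n^{2/3}$.

Suppose that $|A|=|B|=2^k$ and $\bias(A,B)\geq2^{-\ell}$. By Lemma~\ref{lm:rank} we may apply Theorem~\ref{th:duality}, with the constants $c$ and $C_1$, for $r=4n$. Since
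\[
C_1(4n)^{1-c}\ell^c\leq4C_1n(k/Cn)^{Cc}\leq4C_1k/C=k/2,
\]
the polynomial $f$ is constant on some $A'+B'$ with $|A'|,|B'|\geq2^{k/2}\geq2^{40n^{2/3}}$. This contradicts the choice of $f$.
\end{proof}

\section{Further Directions}

Theorem~\ref{th:main} determines the min-entropy needed for constant error when $d\geq4$, but we do not determine it for $d=3$. For cubic dispersers the answer lies between $\Omega(\sqrt n)$ and $O(n^{2/3})$. The loss in Lemma~\ref{lm:frames} is that a frame can cost $n^2$ bits, while its solutions gain only about $k^3$.

The low error question also remains open in general. Theorem~\ref{th:low} covers only cubics, and only min-entropy $n^{1-\Om}$ for a small constant $\Om>0$. For $d\geq4$ the matrix $f(a+b)$ typically has rank of order $n^2$ or more, which is too large for Theorem~\ref{th:duality} to help. Moreover, the exponent $1-c$ in that theorem cannot be less than $1/2$, as inner products of vectors of weight about $\sqrt r$ show (see~\cite{Lov}). Exponentially small error at min-entropy $n^{O(1/d)}$ therefore seems to need a different method.

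Finally, it would be very interesting to find an explicit cubic that is a sumset disperser for min-entropy $n^{1-\Omega(1)}$. The proof of Theorem~\ref{th:low} uses nothing else about $f$, so such a cubic would also be an explicit low error sumset extractor.

\end{document}
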